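# The sharp modulus of stability in Calderón's problem for planar Hölder conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to multiplicative constants, the modulus of stability of the planar inverse conductivity problem in the class $C^{0,\alpha}$, $0<\alpha\le1$. It is $|\log\delta|^{-\alpha}$ for $\alpha\ge1/2$ and $|\log\delta|^{-2\alpha^2}$ for $\alpha\le1/2$. We also show that the quadratic dependence on smoothness in the stability theorem of Clop, Faraco and Ruiz for discontinuous conductivities cannot be removed.

## 1. Introduction

Let $\Omega\subset\mathbb C$ be a bounded Lipschitz domain. Let $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ be the Dirichlet-to-Neumann map of $\nabla\cdot\gamma\nabla u=0$. Astala and Päivärinta [AP] proved that $\Lambda_\gamma$ determines every uniformly elliptic scalar $\gamma$. The stability problem asks how far apart $\gamma_1,\gamma_2$ can be when $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\le\delta$.

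**Previous results.** Logarithmic stability goes back to Alessandrini [A]. For smooth planar conductivities, Santacesaria [S] obtained exponents that grow with the smoothness. For rough planar conductivities the best results are the following.

- Barceló, Faraco and Ruiz [BFR] proved $\|\gamma_1-\gamma_2\|_\infty\le C|\log\delta|^{-a}$ under a $C^{0,\alpha}$ bound, for some $a>0$ depending on the a priori data.
- Clop, Faraco and Ruiz [CFR] proved $\|\gamma_1-\gamma_2\|_2\le C|\log\delta|^{-c\min(s,1/2)^2}$ under a $W^{s,p}$ bound, where $c$ depends on $p$ and the ellipticity. Faraco and Prats [FP] treated general integral moduli of continuity. Prats [P] proposed sharper Sobolev estimates for the Beltrami equation as a route to better stability.
- Mandache [M] showed that the logarithm is unavoidable; see also [KRS, SJ]. His entropy argument bounds the possible exponent by a linear function of the smoothness.

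**New results.** For $0<\alpha\le1$ and $M>0$ define
$$V_p(\delta)=\sup\big\{\|\gamma_1-\gamma_2\|_{L^p(\Omega)}:\ \|\log\gamma_j\|_{C^{0,\alpha}(\overline\Omega)}\le M,\ \|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\le\delta\big\}.$$

**Theorem 1.** *There are $c,C>0$, depending only on $\Omega,\alpha,M$, such that for $0<\delta\le1/2$*
$$c\,|\log\delta|^{-\min(\alpha,\,2\alpha^2)}\le V_\infty(\delta)\le C\,|\log\delta|^{-\min(\alpha,\,2\alpha^2)}.$$

Thus the optimal exponent is independent of the ellipticity, and it changes form at $\alpha=1/2$.

**Theorem 2.** *There is $c=c(\Omega,\alpha,M)>0$ such that $V_1(\delta)\ge c|\log\delta|^{-10\alpha^2}$ for $0<\delta\le1/2$.*

Since $C^{0,\alpha}\subset W^{s,p}$ for $s<\alpha$, the best exponent in the theorem of [CFR] lies between $cs^2$ and $10s^2$ for $s\le1/2$. Its order is therefore optimal, even for conductivities arbitrarily close to $1$. We do not determine the exact exponent for Sobolev classes, and we do not treat $\alpha>1$.

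**Why $2\alpha^2$.** The data resolve frequencies up to $R\approx|\log\delta|$. A layered oscillation of higher frequency and amplitude $R^{-\alpha}$ acts like an anisotropic medium, with anisotropy $R^{-2\alpha}$. This displaces the apparent position of everything behind it by $R^{-2\alpha}$. Such a displacement changes a $C^{0,\alpha}$ function by $R^{-2\alpha^2}$.

**Methods.** The upper bound (Sections 2–5) uses the solutions constructed in [AP] and develops the degree argument introduced there. We average in the spectral parameter, as Haberman and Tataru [HT] do. We then treat the equation in that parameter as a homogenization problem, with correctors in the spirit of Avellaneda and Lin [AL]. The lower bounds (Sections 6–7) use Neishtadt's averaging method [N] and the Gelfand–Levitan–Krein transformation [GL]. We prove the versions of these tools that we need.

**Notation.** We write $D_r=\{|k|\le r\}$ and $\mathbb D=D_1$, and $\operatorname{avg}$ denotes the mean value. The Cauchy transform is $\mathcal C\varphi=\varphi*\frac1{\pi z}$. Implicit constants depend only on $\Omega,\alpha,M$.

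## 2. Preliminaries

### Reduction to the disc

Suppose $\Omega\Subset\Omega'$ and the conductivities are defined on $\Omega'$. Dirichlet's principle gives
$$\langle\Lambda'_\gamma g,g\rangle=\min_{u|_{\partial\Omega'}=g}\Big(\int_{\Omega'\setminus\Omega}\gamma|\nabla u|^2+\langle\Lambda_\gamma u,u\rangle\Big).$$
Hence
$$\|\Lambda'_{\gamma_1}-\Lambda'_{\gamma_2}\|\lesssim\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|+\|\gamma_1-\gamma_2\|_{L^\infty(\Omega'\setminus\Omega)}.\tag{2.1}$$

We also recall why $|\gamma_1-\gamma_2|\lesssim\delta$ on $\partial\Omega$ (compare [B]). Fix $x_0\in\partial\Omega$. Take $g_j$ supported within $1/j$ of $x_0$, with harmonic extensions of Dirichlet integral $1$. By Poincaré's inequality the $g_j$ are bounded in $H^{1/2}$, so they tend weakly to $0$. Their harmonic and $\gamma$-harmonic extensions therefore tend to $0$ in $L^2$. By Caccioppoli's inequality, the energies of both extensions concentrate at $x_0$. Dirichlet's principle then gives $\langle\Lambda_\gamma g_j,g_j\rangle\to\gamma(x_0)$, which proves the claim.

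Put $m_j=\frac12\log\gamma_j$ and scale so that $\Omega\subset D_{1/4}$. Outside $\Omega$, extend $m_j$ by $\inf_{w\in\partial\Omega}(m_j(w)+M|z-w|^\alpha)$ times a fixed cutoff. These extensions differ by $O(\delta)$ outside $\Omega$. By (2.1), in proving the upper bound we may assume that $\Omega$ is the unit disc and that $m_j\in C^{0,\alpha}(\mathbb C)$ is supported in $D_{1/2}$.

### Quoted results

Let $\mu=(1-\gamma)/(1+\gamma)=-\tanh m$.

**(F1)** [AP] For each $k\in\mathbb C$ there are unique solutions $f_\pm=e^{ikz}(1+O(1/z))$ of $\bar\partial f=\pm\mu\overline{\partial f}$. They are continuous in $(z,k)$ and do not vanish. Moreover $\operatorname{Re}(f_+/f_-)>0$ and $f_\pm(z,0)=1$.

**(F2)** [AP] There is a function $\tau(k)$ with $|\tau|\le1$ such that, for all $z,c\in\mathbb C$, the function $U(k)=\operatorname{Re}(cf_+)+i\operatorname{Im}(cf_-)$ solves
$$\partial_{\bar k}U=\tau\overline U.\tag{2.2}$$
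Our $\tau$ is $-i$ times the scattering transform of [AP].

**(F3)** ([BFR]; see also [CFR, Section 2]) $|\tau_1(k)-\tau_2(k)|\le Ce^{C|k|}\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|$.

Define real-linear maps of $\mathbb C$ by
$$\Phi(z,k)\lambda=(\operatorname{Re}\lambda)f_++i(\operatorname{Im}\lambda)f_-,\qquad L_aw=w\cosh a+\bar w\sinh a.$$
By (F1), $\det\Phi>0$. The function $f=\Phi\lambda$ solves $\bar\partial f=\mu\overline{\partial f}$, and it is $C^1$ in $z$ by Schauder theory.

Transposes are taken with respect to the form $\operatorname{Re}(ww')$. Thus the transpose of $c\mapsto ac+b\bar c$ is $c\mapsto ac+\bar b\bar c$. The function in (F2) is $U=\Phi^tc$.

## 3. Estimates for the exponential solutions

Fix $z_0\in\mathbb D$. Let $\rho$ exceed a large constant $\rho_0$, and put $\eta=\rho^{-\alpha}$. Let $m_\rho$ be a mollification of $m$ at scale $1/\rho$. For $k\in D_\rho$ and $|\lambda|=1$ write
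$$g=L_{m_\rho(z)}\Phi(z,k)\lambda=\lambda e^{ikz+\sigma(z)},\qquad\sigma(\infty)=0.$$

**Proposition 3.** *We have $\|\sigma\|_\infty\lesssim\rho\eta$. There are functions $X,\Xi\ge1$ on $D_\rho$, independent of $\lambda$, with*
$$X\lesssim\rho\eta,\qquad\operatorname{avg}X\lesssim1+\rho\eta^2,\qquad\Xi\lesssim\log\rho,\qquad\operatorname{avg}\Xi\lesssim1,$$
*such that $|\sigma(z_0)|\le X(k)$ and*
$$|\sigma(z_0+\zeta)-\sigma(z_0)|\lesssim\eta\,\Xi(k)\,n\log2n\qquad(n\ge1,\ |\zeta|\le n/\rho).$$

*Proof.* Put $\nu=\tanh(m-m_\rho)$. Then $|\nu|\lesssim\eta$ and $|\nabla m_\rho|\lesssim\rho\eta$. Substituting $f=L_{-m_\rho}g$ in the Beltrami equation gives
$$\bar\partial g=-\nu\overline{\partial g}+(\bar g+\nu g)\bar\partial m_\rho .$$
Set $Q=e^{-2i\operatorname{Re}(kz)}(\bar\partial m_\rho+i\bar k\nu)$ and $E=(\bar\lambda/\lambda)e^{\bar\sigma-\sigma}$. Then $|Q|\lesssim\rho\eta1_{\mathbb D}$, $|E|=1$, and
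$$\varphi:=\bar\partial\sigma=QE+\varphi_1,\qquad|\varphi_1|\lesssim\eta(|\partial\sigma|+\rho\eta)1_{\mathbb D},\qquad\sigma=\mathcal C\varphi .$$
Let $P=\max(6,2/\alpha)$. The Beurling transform is bounded on $L^P$ and $\eta$ is small. Therefore
$$\|\nabla\sigma\|_r\lesssim\rho\eta,\qquad\|\varphi_1\|_r\lesssim\rho\eta^2\qquad(2\le r\le P).\tag{3.1}$$
This gives $\|\sigma\|_\infty\lesssim\rho\eta$ and uniform decay at infinity. In particular, $\sigma$ is continuous in $(z,k,\lambda)$.

Write $\langle F\rangle=(\operatorname{avg}_{k\in D_\rho}\sup_\lambda|F|^2)^{1/2}$. Plancherel's theorem, applied to each of the two terms of $Q$, gives for every fixed function $Y$
$$\Big\langle\int YQ\Big\rangle\lesssim\eta\|Y\|_{L^2(\mathbb D)}.\tag{3.2}$$

*Increments.* Let $|\zeta|\le n/\rho$. The increments of $\mathcal C\varphi_1$ over this distance are $O(\rho\eta^2|\zeta|^{1-2/P})=O(\eta n)$. Also
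$$\int\Big|\frac1{\zeta-w}+\frac1w+\frac{\zeta}{w^2}1_{|w|>1/\rho}\Big|\,dA(w)\lesssim\frac n\rho\log2n .$$
So for every $z$,
$$|\sigma(z+\zeta)-\sigma(z)|\lesssim\eta n\log2n+\frac n\rho|b(z)|,\qquad b(z)=\int_{|w-z|>1/\rho}\frac{QE}{(w-z)^2}.$$
Clearly $|b|\lesssim\rho\eta\log\rho$. Put $\Xi=1+\sup_\lambda|b(z_0)|/(\rho\eta)$.

To bound the mean of $\Xi$, divide the plane into squares $S$ of side $\ell=\eta^{-1/2}/\rho$. By the estimate just proved, $E$ oscillates by $O(\eta^{1/2}\log\rho)$ on each square. Let $Y$ be the kernel defining $b(z_0)$. Freezing $E$ on each square and using (3.2), we get
$$\langle b(z_0)\rangle\lesssim\eta\sum_S\|Y\|_{L^2(S\cap\mathbb D)}+\rho\eta^{3/2}\log^2\rho\lesssim\eta(\rho+\ell^{-1}\log\rho)+\rho\eta\lesssim\rho\eta .$$

*The value at $z_0$.* Put $X=1+\sup_\lambda|\sigma(z_0)|$ and $G=Q(w)(w-z_0)^{-1}1_{|w-z_0|>1/(\rho\eta)}$. By (3.1),
$$|\sigma(z_0)|\lesssim1+\rho\eta^2+\Big|\int GE\Big|.$$
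Let $A_n$ be the averaging operator on the grid of squares of side $n/\rho$, for $1\le n\le1/\eta$. By (3.2), $\langle A_nG(w)\rangle\lesssim\rho\eta/(n|w-z_0|)$ and $\langle A_nQ(w)\rangle\lesssim\rho\eta/n$. Both functions are supported in $D_3$. By Minkowski's inequality,
$$\langle\|A_nG\|_{4/3}\rangle+\langle\|A_nQ\|_2\rangle\lesssim\rho\eta/n.\tag{3.3}$$
Poincaré's inequality and (3.1) give
$$\|E-A_nE\|_r\lesssim\eta n\qquad(2\le r\le6).\tag{3.4}$$

We improve (3.4) on average. Let $l=\sqrt n$. Split $\sigma=\mathcal CA_l\varphi+\mathcal C(\varphi-A_l\varphi)$. Apply Poincaré's inequality to the first term and its dual form to the second:
$$\|E-A_nE\|_2\lesssim\|\sigma-A_n\sigma\|_2\lesssim\frac n\rho\|A_l\varphi\|_2+\frac l\rho\|\varphi\|_2 .$$
Writing $E=A_lE+(E-A_lE)$ in the formula for $\varphi$ gives $\|A_l\varphi\|_2\lesssim\|A_lQ\|_2+\rho\eta^2l$. Hence
$$\langle\|E-A_nE\|_2\rangle\lesssim\eta\sqrt n+\eta^2n^{3/2}\lesssim\eta\sqrt n .$$
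Interpolation with (3.4) for $r=6$ yields $\langle\|E-A_nE\|_4\rangle\lesssim\eta n^{7/8}$.

Let $n_*$ be the largest power of two not exceeding $1/\eta$. Summing over powers of two,
$$\int GE=\int G(E-A_1E)+\sum_{n<n_*}\int(A_nG)(E-A_{2n}E)+\int(A_{n_*}G)E .$$
We have $\|G\|_{4/3}\lesssim\rho\eta$. By Hölder's inequality and (3.3), the mean of $\sup_\lambda|\int GE|$ is $\lesssim\rho\eta^2(1+\sum n^{-1/8})\lesssim\rho\eta^2$. ∎

## 4. The equation in the spectral parameter

Put $L=L_{m(z_0)}$ and
$$\Psi(k)=(L\Phi(z_0,k))^t,\qquad W_\zeta(k)=\big(L\Phi(z_0+\zeta,k)\Phi(z_0,k)^{-1}L^{-1}\big)^t .$$
Then $\Psi(0)=L$ and $W_\zeta(0)=I$. Let $\mathcal S(D_r)$ be the real vector space of continuous $h$ on $D_r$ such that $\Psi h$ solves (2.2) in the interior. By (F2), it contains the constants and all the functions $W_\zeta(\cdot)c$.

A solution of (2.2) has the form $e^sF$ with $F$ holomorphic and $s=\mathcal C(1_{D_r}\tau\overline U/U)$ continuous. Since $\det\Psi>0$, we obtain:

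**(Z)** *A nonconstant $h\in\mathcal S$ takes each value at isolated points, with positive local degree. In particular $h$ is open, and $\operatorname{Re}h$ and $\operatorname{Im}h$ obey the maximum and minimum principles.*

Proposition 3 gives the following estimates for $c\ne0$, with exponents that are continuous in all variables:
$$\Psi(k)c=c\exp\big(ikz_0+O(X(k))\big)\qquad(k\in D_\rho),\tag{4.1}$$
$$W_\zeta(k)c=c\exp\big(ik\zeta+e(\zeta,k,c)\big),\qquad|e|\lesssim1+(1+|k|)^{1-\alpha/2}\min(|\zeta|,1).\tag{4.2}$$
Moreover, for $k\in D_\rho$, $1\le n\le\eta^{-1/8}$ and $|\zeta|\le n/\rho$,
$$|W_\zeta(k)c-e^{ik\zeta}c|\lesssim|e^{ik\zeta}c|\,\eta\,\Xi(k)\,n\log2n.\tag{4.3}$$

To verify these, first omit the transposes. We have $L_aw=we^{O(|a|)}$, and $m(z_0)-m_\rho(z_0+\zeta)=O(\min(1,\eta n))$ for $|\zeta|\le n/\rho$. The estimates then follow from Proposition 3, with $\rho=\max(|k|,\rho_0)$ in (4.2). Transposition preserves operator norms and fixes complex-linear maps, which gives (4.3). For a map $c\mapsto ac+b\bar c$ with $|b|<|a|$, it also preserves the singular values and changes the argument of the image by less than $\pi$. This gives (4.1) and (4.2).

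The first lemma is a Schwarz lemma for logarithms.

**Lemma 4.** *Let $R$ be large and $1\le A\le R$. Suppose $h=e^H\in\mathcal S(D_R)$, with $H$ continuous, $|H(0)|\lesssim1$, $\sup|H|\lesssim R$ and $\operatorname{avg}|H|\lesssim A$. Then $|H|\lesssim1$ on $D_{R/(4A)}$.*

*Proof.* Suppose $|H|\le B$ on a disc $\{|k-k_0|\le r\}\subset D_R$, where $B\ge1$ and $r\ge\frac12R^{1-\alpha/4}$. We claim that for $|k_1-k_0|<r$,
$$|H(k_1)-H(k_0)|\lesssim1+\frac Br\Big(|k_1-k_0|+(1+|k_0|+|k_1|)^{1-\alpha/2}\Big).\tag{4.4}$$
Assume $k_1\ne k_0$. Put $c_\zeta=W_\zeta(k_0)^{-1}h(k_0)$ and
$$H_\zeta(k)=H(k_0)+i(k-k_0)\zeta+e(\zeta,k,c_\zeta)-e(\zeta,k_0,c_\zeta).$$
Then $e^{H_\zeta}=W_\zeta c_\zeta\in\mathcal S$. The map $\zeta\mapsto H_\zeta(k_1)$ is a bounded continuous perturbation of an invertible linear map, so it is onto. Choose $\zeta$ with $H_\zeta(k_1)=H(k_1)$.

Suppose $|\zeta|\ge CB/r$ with $C$ large. By (4.2), $H_\zeta-H$ has winding number $1$ on $|k-k_0|=r$. Each of its zeros is a zero of $e^{H_\zeta}-h$ with the same local degree, which is positive by (Z). But it has two zeros, $k_0$ and $k_1$. This contradiction shows that $|\zeta|\lesssim B/r$, and (4.2) gives (4.4).

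Now let $k_0$ maximize $(1-|k|/R)^{4/\alpha}|H(k)|$, and put $d=1-|k_0|/R$. If $d\le R^{-\alpha/4}$, or if $|H(k_0)|$ is below a large constant, the maximum is $O(1)$. Otherwise apply (4.4) with $r=dR/2$ and $B=2^{4/\alpha}|H(k_0)|$. It shows that $|H|\ge|H(k_0)|/2$ on a disc of radius $cdR$, so $d^2|H(k_0)|\lesssim A$.

In all cases the maximum is $O(A)$, and thus $|H|\lesssim A$ on $D_{R/2}$. Applying (4.4) with center $0$ and radius $R/2$ finishes the proof. ∎

Next we construct elements of $\mathcal S$ close to monomials. Write $x=k/\rho$. Put $P_0=I$, and for integers $1\le n\le\eta^{-1/8}$ put
$$P_n(x)c=\frac{n!}{n^n}\operatorname*{avg}_{|u|=1}W_{-inu/\rho}(k)(u^{-n}c).$$
Then $P_nc\in\mathcal S$ and $P_n(0)=0$. By (4.3) and Stirling's formula,
$$|P_n(x)c-cx^n|\lesssim|c|\,\eta\,\Xi(k)\,n^2e^{-n(1-|x|)}\qquad(|x|\le1).\tag{4.5}$$

**Lemma 5.** *Let $\rho$ be large and $\rho'=4^{-16}\rho$. If $h\in\mathcal S(D_\rho)$ and $|h|\le1$, there is a holomorphic polynomial $p$ with*
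$$|h(0)-p(0)|+\operatorname*{avg}_{D_{\rho'}}|h-p|\lesssim\rho^{-\alpha}.$$

*Proof.* We first prove a one-step statement. Let $h\in\mathcal S(D_{2\rho})$ with $|h|\le1$. Then there are a polynomial $p$ and $\tilde p\in\mathcal S$ such that
$$\tilde p(0)=p(0),\qquad|\tilde p-p|\lesssim\eta\,\Xi\quad\text{and}\quad|h-\tilde p|\lesssim\varepsilon:=\eta^{1/16}\quad\text{on }D_{\rho/2}.\tag{4.6}$$

By (4.5) at scale $2\rho$, there are functions $P(\cdot)c\in\mathcal S$, real-linear in $c$, with $P(x)c=cx+O(\eta^{1/2}|c|)$ on $|x|\le2$. Take $x_0,x_1\in\mathbb D$ with $|x_1-x_0|\ge C\eta^{1/2}$. We can choose $c$ so that
$$(P(x)-P(x_0))c-h(x)+h(x_0)$$
vanishes at $x_1$ as well as at $x_0$. If $|c|\ge4$, this function has winding number $1$ on $|x|=2$, contrary to (Z). Hence $|c|<4$. Using a third point to handle closer pairs, we get
$$|h(x_1)-h(x_0)|\lesssim|x_1-x_0|+\eta^{1/2}\qquad(x_0,x_1\in\mathbb D).$$

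Consequently, the Fejér mean of $h|_{|x|=1}$ of degree $\lfloor\eta^{-1/8}\rfloor$ approximates $h$ on that circle within $O(\varepsilon)$. Write this mean as $p+\bar r$, where $p,r$ are polynomials in $x$ with coefficients bounded by $1$, and $r(0)=0$. Define $\tilde p,\tilde r\in\mathcal S$ by replacing each monomial $cx^n$ by $P_nc$. By (4.5), the first two assertions of (4.6) hold, and $|\tilde p-p|+|\tilde r-r|\lesssim\varepsilon$ on $\mathbb D$.

Both $\operatorname{Re}(h-\tilde p-\tilde r)$ and $\operatorname{Im}(h-\tilde p+\tilde r)$ are $O(\varepsilon)$ on the unit circle. By (Z), the same holds inside. Thus
$$h-\tilde p=\bar r+O(\varepsilon)\quad\text{on }\mathbb D.$$
Suppose $|r'(x)|>C\varepsilon$ at some $|x|\le1/2$, with $C$ large. By Bloch's theorem, $r$ maps a subdomain of $\mathbb D$ conformally onto a disc whose radius is a large multiple of $\varepsilon$. Then $h-\tilde p$, minus a constant, has winding number $-1$ on a positively oriented Jordan curve. This contradicts (Z). So $|r|\lesssim\varepsilon$ on $|x|\le1/2$, which proves (4.6).

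Now apply (4.6) sixteen times, each time to the normalized remainder from the previous step. Each step divides the radius by $4$ and gains a factor $O(\rho^{-\alpha/16})$. The sum of the sixteen rescaled polynomials has the required properties. ∎

## 5. The upper bound in Theorem 1

Subscripts $1,2$ refer to the two conductivities, with the same point $z_0$. We may assume that $\delta$ is small. Put $R=c_1|\log\delta|$ with $c_1$ small, and let $\Theta(k)=\Psi_1(k)^{-1}\Psi_2(k)$. By (4.1), $\|\Psi_j^{\pm1}\|\le e^{CR}$ on $D_R$.

*Step 1: transfer of solutions.* We claim that for $r\le R$ and $h\in\mathcal S_2(D_r)$ there is $h^*\in\mathcal S_1(D_r)$ with
$$|h^*-\Theta h|\le\delta^{1/2}\sup|h|.\tag{5.1}$$
Put $U=\Psi_2h$ and $F=(\tau_1-\tau_2)\overline U$. Consider the equation $Z=\mathcal C(1_{D_r}(\tau_1\overline Z+F))$ in $C_0(\mathbb C)$. For any solution, $s=\mathcal C(1_{D_r}\tau_1\overline Z/Z)$ satisfies $|s|\le2R$, and $\bar\partial(e^{-s}Z)=1_{D_r}e^{-s}F$. Hence $|Z|\le2Re^{4R}\sup|F|$.

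By this bound and the Fredholm alternative, a solution exists. Set $h^*=\Psi_1^{-1}(U+Z)$. Then (F3) gives (5.1) if $c_1$ is small.

*Step 2: boundedness of $\Theta$.* Apply (5.1) on $D_R$ to the constants $h=1$ and $h=i$. By (4.1), and since $\delta^{1/2}\|\Theta^{-1}\|\le1/2$, we have $h^*=e^H$ with $|H|\lesssim X_1+X_2$. Here the $X_j$ are taken at scale $R$. Also $|H(0)|\lesssim1$, because $\Phi_j(z,0)=I$.

Lemma 4 applies with $A=1+R^{1-2\alpha}$. Thus
$$\|\Theta\|\lesssim1\ \text{ on }D_\rho,\qquad\rho=\frac R{4A}\asymp R^{\min(1,2\alpha)}.$$

*Step 3: recovery of the conductivity.* Write $\Theta c=ac+b\bar c$, $x=k/\rho$ and $\eta=\rho^{-\alpha}$. Then
$$2b=\Theta1+i\Theta i,\qquad2b\bar x=\Theta x+i\Theta(ix),\qquad b(0)=\sinh(m_2(z_0)-m_1(z_0)).$$
Apply (5.1) and Lemma 5 to four elements of $\mathcal S_2(D_\rho)$: the constants $1,i$, and the functions $P_1(x)1$, $P_1(x)i$ built from $\gamma_2$. Using (4.5), we obtain holomorphic polynomials $b_0,b_1$ with
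$$|b(0)-b_0(0)|+\operatorname*{avg}_{D_{\rho'}}\big(|b-b_0|+|b\bar x-b_1|\big)\lesssim\eta .$$
Hence $\operatorname{avg}\,x(b_0\bar x-b_1)=O(\eta)$. By the mean value property, this average equals $b_0(0)\operatorname{avg}_{D_{\rho'}}|x|^2$, and the last factor is a positive absolute constant. So $|b(0)|\lesssim\eta$, that is,
$$|\gamma_1(z_0)-\gamma_2(z_0)|\lesssim|\log\delta|^{-\min(\alpha,2\alpha^2)}.$$
All constants are independent of $z_0$. ∎

## 6. Layered conductivities and the proof of Theorem 2

### The radial problem

A *profile* is a Lipschitz function $m$ on $[0,\infty)$ with $m(0)=0$, $|m|\le1$, and $q=m'$ compactly supported. It defines $\gamma(z)=e^{2m(-\log|z|)}$ in the unit disc. We may shrink this disc into $\Omega$ and extend $\gamma$ by $1$. By (2.1), it suffices to construct examples in the unit disc.

If $|m|\le A$ and $|m'(t)|\le A\ell e^{-t}$ with $\ell\ge1$, then $\|\log\gamma\|_{C^{0,\alpha}}\lesssim A\ell^\alpha$. This will show that all our examples have norm $O(a)$, where $a>0$ is a parameter. We fix $a$ so small that they are admissible.

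The function $u(t)e^{\pm in\theta}$, with $t=-\log|z|$, solves the conductivity equation exactly when $p=(e^mu,-e^mu'/n)$ solves
$$p_1'=qp_1-np_2,\qquad p_2'=-np_1-qp_2.\tag{6.1}$$
For $n\in\mathbb C$, the *Weyl solution* is the solution proportional to $e^{-nt}(1,1)$ for large $t$. For this solution put $\mathcal N(n)=p_1(0)/p_2(0)$. For integers $n\ge1$ we have $\Lambda_\gamma e^{\pm in\theta}=(n/\mathcal N(n))e^{\pm in\theta}$, and $\mathcal N(n)\asymp1$ by Dirichlet's principle. Hence
$$\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\lesssim\sup_{n\in\mathbb N}|\mathcal N_1(n)-\mathcal N_2(n)|.\tag{6.2}$$

From (6.1), $(\operatorname{Re}p_1\bar p_2)'=-(\operatorname{Re}n)|p|^2$. So for $\operatorname{Re}n\ge0$ the Weyl solution has $\operatorname{Re}p_1\bar p_2>0$. Equivalently, $r=(p_1-p_2)/(p_1+p_2)$ satisfies $|r|<1$. If $m=0$ on $[0,1]$, it follows that
$$\mathcal N(n)-1=\frac{2r(0)}{1-r(0)},\qquad|r(0)|\le e^{-2\operatorname{Re}n}.\tag{6.3}$$
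For real $n\ge1$ we may take $p_1,p_2>0$. The logarithmic derivative of $e^{-m}p_1+e^mp_2$ is then at most $-cn$. Thus
$$|p(t)|\lesssim e^{-cnt}|p(0)|.\tag{6.4}$$

### The lower bound with exponent $\alpha$

Fix a nonzero real $\chi\in C_c^\infty(0,1)$. For $b\in\mathbb R^{N+1}$ with $\max|b_j|=1$, put
$$m_b(t)=aN^{-\alpha}\sum_{j=0}^Nb_j\,\chi\big((N+1)(t-1)-j\big).$$
By the Borsuk–Ulam theorem, some pair $m_b,m_{-b}$ has the same values $\mathcal N(1),\dots,\mathcal N(N)$. By (6.2) and (6.3), their boundary maps differ by $O(e^{-2N})$. Hence $V_\infty(\delta)\gtrsim|\log\delta|^{-\alpha}$. This completes the proof of Theorem 1 for $\alpha\ge1/2$.

### Almost reflectionless layers

**Lemma 6.** *There is an absolute $c_0>0$ with the following property. Let $0<\eta\le c_0$ and $J\in\mathbb N$. Let $\chi$ be smooth, real and supported in $[1,5]$, with $|\chi^{(i)}|\le H^i$ for $0\le i\le2J$. Suppose $JH\le c_0\omega$, and put $m=\eta\chi(t)\cos\omega t$.*

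*Then there is $V(t,\theta;n)$, $2\pi$-periodic in $\theta$, holomorphic in $|n|\le c_0\omega$ and real for real $n$, such that the following hold with $v(t,n)=V(t,\omega t;n)$.*

1. $|V-\eta\chi\cos\theta|\lesssim\eta|n|/\omega$.
2. $|v'-m'-n\sinh2v|\lesssim\omega2^{-J}$.
3. *$V(t,\cdot)$ depends on $t$ and $\chi$ only through the numbers $\chi^{(i)}(t)$, and vanishes if they all vanish. On an interval where $\chi=1$, it depends on $n,\omega$ only through $n/\omega$.*
4. $\int(\cosh2v-\operatorname{avg}_\theta\cosh2V)\,dt=O(2^{-J})$.

*Proof.* Work with functions satisfying $F(t,\theta+\pi)=-F(t,\theta)$. This class is preserved by $\sinh$. On it, $\partial_\theta$ has the bounded inverse $F\mapsto-\frac12\int_\theta^{\theta+\pi}F$. Put $V_0=\eta\chi\cos\theta$, $\psi_0=0$, and
$$\psi_{j+1}=\omega^{-1}\partial_\theta^{-1}\big(n\sinh2(V_0+\psi_j)-\partial_t\psi_j\big).$$
The norms $\|F\|_l=\sum_{i\le l}\|\partial_t^iF\|_\infty/(H^ii!)$ are submultiplicative. They satisfy $\|\partial_tF\|_{l-1}\le lH\|F\|_l$ and $\|V_0\|_{2J}\le3\eta$. Thus $\|\psi_1\|_{2J}\lesssim\eta|n|/\omega$. By induction, for $1\le j\le J$,
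$$\|\psi_{j+1}-\psi_j\|_{2J-j}\le C\frac{|n|+JH}\omega\|\psi_j-\psi_{j-1}\|_{2J-j+1}\le\tfrac12\|\psi_j-\psi_{j-1}\|_{2J-j+1}.$$

Take $V=V_0+\psi_J$. Properties 1 and 3 follow at once. The error in property 2 is
$$\partial_t(\psi_J-\psi_{J-1})-n\big(\sinh2(V_0+\psi_J)-\sinh2(V_0+\psi_{J-1})\big),$$
which has the stated size.

For property 4, let $F=\cosh2V-\operatorname{avg}_\theta\cosh2V$. Integrate by parts $J$ times, using antiderivatives in $\theta$ of mean zero:
$$\int F(t,\omega t)\,dt=(-\omega)^{-J}\int(\partial_t^J\partial_\theta^{-J}F)(t,\omega t)\,dt.$$
Since $\|F\|_J\lesssim1$, this is $O((CJH/\omega)^J)=O(2^{-J})$. ∎

Put $S(t,n)=-n\int_0^t\cosh2v(s,n)\,ds$ and
$$p^\pm(t)=e^{S(t,\pm n)}\big(e^{v(t,\pm n)},\ \pm e^{-v(t,\pm n)}\big).\tag{6.5}$$
By property 2, each of $p^\pm$ solves (6.1) with $q$ changed by $O(\omega2^{-J})$ on $\operatorname{supp}\chi$. Outside this support, $p^\pm$ is proportional to $(1,\pm1)$.

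### Proof of Theorem 2

We build two stacks of layers that act almost identically, except that one appears thicker than the other.

Let $N$ be large and $J=C_1N$, with $C_1$ a large integer. By Markov's inequality, every polynomial $P$ of degree at most $J$ satisfies $|P(0)|\le2\sup_{[1/(4J^2),1]}|P|$. By the Hahn–Banach and Carathéodory theorems, there are $x_i\in[1/(4J^2),1]$ and real $\nu_i$ such that
$$P(0)=\sum_{i=1}^{J+2}\nu_iP(x_i)\quad(\deg P\le J),\qquad\sum|\nu_i|\le2.\tag{6.6}$$

Fix a smooth ramp rising from $0$ to $1$ over an interval of length $1/(J+2)$, with $i$-th derivative bounded by $(CJ^2)^i$ for $i\le2J$. One is obtained by convolving a step function with $2J$ normalized indicators of short intervals and one smooth bump. Let $\omega_0=C'J^3$ with $C'$ large, $\omega_i=\omega_0/x_i$, and $\eta=aJ^{-5\alpha}$.

Define profiles $m^\pm$ by placing $J+2$ blocks side by side in $[1,5]$. Block $i$ is $\eta\chi_i^\pm(t)\cos\omega_it$. Here $\chi_i^\pm$ consists of the ramp, a plateau of length $\max(\pm\nu_i,0)$, and the reversed ramp. Since $\omega_i\lesssim J^5$, both profiles have Hölder norm $O(a)$.

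Apply Lemma 6 to each block. This defines $v$, $S$ and (6.5) for each whole stack. On a plateau, $\operatorname{avg}_\theta\cosh2V-1=\mathcal H(n/\omega_i)$, where $\mathcal H$ is independent of $i$, holomorphic and bounded on $D_{c_0}$. Put $\Delta=\mathcal H(0)\asymp\eta^2$.

By properties 3 and 4, the contributions of the ramps to $S^+-S^-$ cancel, up to the error in property 4. Apply (6.6) to the Taylor polynomial of $x\mapsto\mathcal H(nx/\omega_0)$. For $|n|\le N$ we get
$$S^+(5,n)-S^-(5,n)=-n\sum_i\nu_i\mathcal H(nx_i/\omega_0)+O(NJ2^{-J})=-n\Delta+O(NJ2^{-J}).$$

In the variables $(e^{-m}p_1,e^mp_2)$, the system (6.1) has coefficients $O(N)$. By Gronwall's inequality and (6.5), the transfer matrix of $m^+$ over $[0,5]$ and that of $m^-$ over $[0,5+\Delta]$ differ by $O(J^62^{-J}e^{CN})$. These matrices and their inverses have norm at most $e^{CN}$. The constant $C$ does not depend on $C_1$.

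Fix a nonzero real $\chi\in C_c^\infty(6,7)$ and put $G(t)=a\Delta^\alpha\chi(t)\sin(\pi t/\Delta)$. Consider
$$m_1(t)=m^+(t)+G(t),\qquad m_2(t)=m^-(t)+G(t-\Delta).$$
Both are admissible. Their Weyl solutions can be normalized to agree at $t=5$ and $t=5+\Delta$ respectively. Taking $C_1$ large, we obtain $|\mathcal N_1(n)-\mathcal N_2(n)|\lesssim e^{-N}$ for $1\le n\le N$. By (6.3), the same holds for $n>N$.

So the boundary maps differ by $O(e^{-N})$. On the other hand, the shift by $\Delta$ reverses the sign of the sine, and therefore
$$\|\gamma_1-\gamma_2\|_{L^1}\gtrsim\Delta^\alpha\asymp N^{-10\alpha^2}.\qquad∎$$

## 7. The lower bound in Theorem 1 for $\alpha<1/2$

The sharp exponent requires an error $e^{-c\omega}$ from a layer of frequency $\omega$. We reach it by correcting the spectral data.

### The Gelfand–Levitan transformation

Let $m$ be a smooth profile vanishing near $0$, with $|m|\le1/2$. Extend $q$ to an odd function on $\mathbb R$, and put
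$$D_qg(t)=g'(t)-q(t)g(-t).$$
The formula $g(\pm t)=\frac12(p_1(t)\pm p_2(t))$, $t>0$, identifies solutions of (6.1) with solutions of $D_qg=-ng$ on $\mathbb R\setminus\{0\}$. The jump of $g$ at $0$ is $[g]=p_2(0)$, and $g(0+)+g(0-)=p_1(0)$.

Let $y(t,\xi)$ be the continuous solution of $D_qy=i\xi y$ with $y(0,\xi)=1$. It is entire in $\xi$. It satisfies $y(-t,\xi)=y(t,-\xi)$, which equals $\overline{y(t,\xi)}$ for real $\xi$.

**Lemma 7.** *Let $w$ be real, even, integrable and compactly supported. Put*
$$F(t,s)=\int y(t,\xi)y(s,-\xi)w(\xi)\,d\xi .$$
*Suppose that $\varepsilon$ is below a small absolute constant, and that for $|t|,|s|\le T$*
$$\int_{-T}^Te^{|t-r|}|F(t,r)|\,dr\le\varepsilon,\qquad e^{|t-s|}|F(t,s)|\le\varepsilon\rho,\qquad\int|y(t,\xi)w(\xi)|\,d\xi\le B.\tag{7.1}$$
*Then there is a profile $\tilde m$ with $|\tilde m-m|\lesssim\varepsilon$ and $\tilde q=q$ on $(T,\infty)$, such that*
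$$\tilde q(t)=q(t)-2F(t,-t)+O(\varepsilon^2\rho e^{-2t})\qquad(0<t<T),$$
$$\tilde{\mathcal N}(n)=\mathcal N(n)+2\int\frac{w(\xi)}{n+i\xi}\,d\xi+O\big((1+B)e^{-cT}\big)\qquad(n\in\mathbb N).$$

*Proof.* The kernel $F$ is real and $C^1$, with $F(-t,-s)=F(t,s)$. Also $(D_t+D_s)F=0$, where $D_t,D_s$ denote $D_q$ acting in the indicated variable. By a Neumann series, the equation
$$K(t,s)+F(t,s)+\int_{-|t|}^{|t|}K(t,r)F(r,s)\,dr=0\tag{7.2}$$
has a unique solution. It is real, is $C^1$ for $t\ne0$, and satisfies $K(-t,-s)=K(t,s)$. Moreover
$$\int e^{|t-s|}|K(t,s)|\,ds\le2\varepsilon,\qquad|K+F|\le2\varepsilon^2\rho e^{-|t-s|}.$$

Put $\tilde q(t)=q(t)+2K(t,-t)$ on $(0,T)$ and $\tilde q=q$ beyond $T$. Extend $\tilde q$ oddly, and let $\tilde m(t)=\int_0^t\tilde q$. Define
$$Ug(t)=g(t)+\int_{-|t|}^{|t|}K(t,s)g(s)\,ds .$$
For $t>0$, apply $D_t+D_s$ to (7.2) and integrate by parts, using that $D_q$ is formally skew-adjoint. With $Z=(D_t+D_s)K$ this gives
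$$Z(t,s)+\int_{-t}^tZ(t,r)F(r,s)\,dr+2K(t,-t)F(-t,s)=0 .$$
By uniqueness in (7.2), $Z(t,s)=2K(t,-t)K(-t,s)$. Another integration by parts now gives, for $g$ that is $C^1$ apart from a jump at $0$,
$$D_{\tilde q}Ug=UD_qg+[g]K(\cdot,0)\qquad(0<|t|<T).\tag{7.3}$$
The case $t<0$ follows from the case $t>0$ by reflection.

Take $g=e^{m(|t|)}$, so that $D_qg=0$. Then $Ug$ is even, tends to $1$ at $0$, and satisfies $D_{\tilde q}Ug=0$. Hence $Ug=e^{\tilde m(|t|)}$, which shows that $|\tilde m-m|\lesssim\varepsilon$.

Next let $g$ be the Weyl solution for $q$, normalized by $[g]=1$. Put
$$g^\sharp=g+\int\frac{y(\cdot,\xi)w(\xi)}{n+i\xi}\,d\xi .$$
Then $(D_q+n)g^\sharp=F(\cdot,0)$ away from $0$. By (7.3), and (7.2) at $s=0$, we get $(D_{\tilde q}+n)Ug^\sharp=0$.

The corresponding solution of (6.1) has initial value $(\mathcal N(n)+2\int w/(n+i\xi),\,1)$. By (6.4) and (7.1), it is $O(1+B)$ at $t=T$. Its Wronskian with the Weyl solution for $\tilde q$ is constant. Evaluating this Wronskian at $0$ and at $T$, and using (6.4), proves the last assertion. ∎

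### One layer

Let $\alpha<1/2$, let $\omega$ be large, and put $\eta=a\omega^{-\alpha}$. Fix a nonzero Gevrey function $0\le\chi\le1$ supported in $[1,2]$, with $|\chi^{(i)}|\le(Ci^2)^i$. Apply Lemma 6 to $m=\eta\chi\cos\omega t$ with $J=\lceil40\log_2\omega\rceil$. Set
$$\Delta=\int(\cosh2m-1)\,dt\asymp\eta^2,\qquad\rho=\frac1\Delta,\qquad\kappa=\frac{c_0\omega}4,$$
and let $\mathcal R=\{|\operatorname{Re}\xi|\le\kappa,\ |\operatorname{Im}\xi|\le2\}$. Property 1 gives
$$S(t,n)=-nt+O(|n|/\rho),\qquad S(t,n)=-nt-n\Delta\big(1+O(|n|/\omega)\big)\ \text{ for }t\ge2.\tag{7.4}$$

The Wronskian of $p^+$ and $p^-$ is $-2e^{S(t,n)+S(t,-n)}\cosh(v(t,n)-v(t,-n))$. By property 2, its logarithmic derivative is $O(\omega2^{-J})$. For imaginary $n$ we have $S(t,-n)=\overline{S(t,n)}$, so $\operatorname{Re}S=O(1)$ on $[0,2]$. Cauchy's estimate gives $\partial_nS=O(1)$, which extends this bound to $in\in\mathcal R$.

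For these $n$, the matrix $(p^+,p^-)$ and its inverse are therefore bounded on $[0,2]$. By variation of constants, $p^\pm$ lie within $O(\omega^{-30})$ of the true solutions that agree with them at either endpoint. We draw two conclusions.

First, $f=\mathcal N-1$ is $O(\omega^{-30})$ for $in\in\mathcal R$. Together with (6.3), this shows that $f$ is holomorphic and
$$|f(n)|\lesssim e^{-2\operatorname{Re}n}\qquad\text{for }\operatorname{Re}n\ge-2,\ |\operatorname{Im}n|\le\kappa.\tag{7.5}$$

Second, for $0\le t\le2$ and $\xi\in\mathcal R$,
$$y(t,\xi)=e^{S(t,-i\xi)}\cosh v(t,-i\xi)+e^{S(t,i\xi)}\sinh v(t,i\xi)+O(\omega^{-30}).$$
For $t\ge2$ we have $y(t,\xi)=e^{i\xi(t-2)}y(2,\xi)$. So for all real $t$ and all $\xi\in\mathcal R$,
$$y(t,\xi)=A_+(t,\xi)e^{i\xi t}+A_-(t,\xi)e^{-i\xi t}+O(\omega^{-30}|e^{i\xi t}|).\tag{7.6}$$
The amplitudes $A_\pm$ are holomorphic and $O(e^{C|\xi|/\rho})$ in $|\xi|\le4\kappa$. They are bounded on $\mathcal R$, and $A_-=0$ for $|t|\ge2$. For the zero profile, (7.6) holds with $A_+=1$ and $A_-=0$.

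### The two conductivities

Let $\phi=1_{[-\kappa/2,\kappa/2]}*(\pi\kappa)^{-1/2}e^{-\xi^2/\kappa}$. This function is entire. With $b=\operatorname{Im}\xi$, it satisfies:

- $|\phi|\le e^{b^2/\kappa}$ everywhere;
- $|\phi|\le e^{b^2/\kappa-\kappa/4}$ when $|\operatorname{Re}\xi|=\kappa$;
- $|1-\phi|\le e^{b^2/\kappa-\kappa/16}$ when $|\operatorname{Re}\xi|\le\kappa/4$.

Put $\epsilon=a\rho^{-\alpha}$, $T=\kappa/20$, and
$$w_0(\xi)=-\frac{f(i\xi)+f(-i\xi)}{4\pi},\qquad w_1(\xi)=\epsilon\,e^{-\xi^2/\rho^2}\cos8\xi .$$
We apply Lemma 7 twice:

- to the layer $m$, with $w=\phi(w_0+w_1)1_{[-\kappa,\kappa]}$, obtaining $m_1$;
- to the zero profile, with $w=\phi w_11_{[-\kappa,\kappa]}$, obtaining $m_2$.

The term $w_0$ cancels the remaining reflection of the layer. The term $w_1$ creates a bump at apparent depth $4$.

*The hypotheses hold.* In the integral for $F(t,s)$, move the contour to the side $\operatorname{Im}\xi=\pm2$ of $\mathcal R$ on which $|e^{i\xi(t-s)}|=e^{-2|t-s|}$. The vertical pieces contribute $O(e^{-\kappa/4})$. For $|t|,|s|\le T$ this is $O(\omega^{-5}e^{-2|t-s|})$.

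Since $\rho\asymp\omega^{2\alpha}$ and $2\alpha<1$, the analytic continuation of $w$ equals $w_1+O(\omega^{-30})$ on $\mathcal R$ in both cases. Insert this and (7.6). Up to another error $O(\omega^{-5}e^{-2|t-s|})$, we are left with at most eight integrals
$$\frac\epsilon2\int A_\pm(t,\xi)A_\pm(s,-\xi)\,e^{-\xi^2/\rho^2}e^{i\xi x}\,d\xi,\qquad x=\pm t\pm s\pm8 .$$
Each nonzero term has $|x-(t-s)|\le16$.

Move each contour to the line $\operatorname{Im}\xi=\pm\rho$ on which $|e^{i\xi x}|=e^{-\rho|x|}$. Along the vertical pieces $|e^{i\xi x}|$ does not increase, and the Gaussian makes their contribution $O(\omega^{-5}e^{-2|t-s|})$. Therefore
$$|F(t,s)|\lesssim\omega^{-5}e^{-2|t-s|}+\epsilon\rho\sum_xe^{-\rho|x|},$$
where the sum is over the nonzero terms. This gives (7.1) with $\varepsilon=C\epsilon$ and $B\lesssim\omega$.

By Lemma 7, both corrections are $O(\epsilon)$, with derivatives $O(\epsilon\rho e^{-2t})$. Their Hölder norms are thus $O(\epsilon\rho^\alpha)=O(a)$. So $m_1$ and $m_2$ are admissible.

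*The data are exponentially close.* We claim that, uniformly for $n\in\mathbb N$,
$$2\int_{-\kappa}^\kappa\frac{\phi w_0}{n+i\xi}\,d\xi=-f(n)+O(e^{-c\omega}).\tag{7.7}$$
Choose a half-integer $Y\in[\kappa/2,\kappa]$. Move the term containing $f(-i\xi)$ to $\operatorname{Im}\xi=Y$, and the term containing $f(i\xi)$ to $\operatorname{Im}\xi=-Y$. By (7.5) and the bounds for $\phi$, all the new sides contribute $O(e^{-c\omega})$.

If $n<Y$, the pole at $\xi=in$ contributes $-\phi(in)f(n)=-f(n)+O(e^{-c\omega})$. If $n>Y$, no pole is crossed, and $f(n)=O(e^{-c\omega})$. This proves (7.7).

By Lemma 7 and (7.7), both $\mathcal N_1(n)$ and $\mathcal N_2(n)$ equal
$$1+2\int_{-\kappa}^\kappa\frac{\phi w_1}{n+i\xi}\,d\xi+O(e^{-c\omega}).$$
By (6.2), $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\lesssim e^{-c\omega}$.

*The conductivities differ.* Let $t=4+x/\rho$ with $0\le x\le1$. We have $F(t,-t)=\int y(t,\xi)^2w\,d\xi$. Substitute $\xi=\rho u$. For the zero profile, $y^2=e^{8i\xi}e^{2ixu}$. For the layer, (7.4) gives
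$$y^2=e^{8i\xi}e^{2i(x+1)u}+o(1)$$
as $\omega\to\infty$, locally uniformly in $u$.

In both cases $y$ is bounded on $[-\kappa,\kappa]$. By dominated convergence and the Riemann–Lebesgue lemma, uniformly in $x$,
$$F_1(t,-t)=\epsilon\rho\Big(\tfrac{\sqrt\pi}2e^{-(x+1)^2}+o(1)\Big),\qquad F_2(t,-t)=\epsilon\rho\Big(\tfrac{\sqrt\pi}2e^{-x^2}+o(1)\Big).$$
Lemma 7 now gives
$$m_1'(t)-m_2'(t)=\sqrt\pi\,\epsilon\rho\,\big(e^{-x^2}-e^{-(x+1)^2}+o(1)\big)\gtrsim\epsilon\rho .$$
Integrating over $[4,4+1/\rho]$, we find
$$\|\gamma_1-\gamma_2\|_\infty\gtrsim\epsilon\asymp\omega^{-2\alpha^2}.$$
Taking $\omega=C|\log\delta|$ proves $V_\infty(\delta)\gtrsim|\log\delta|^{-2\alpha^2}$ for small $\delta$. Here, as in Section 6, the remaining values of $\delta$ follow because $V_p$ is nondecreasing. This completes the proof of Theorem 1. ∎
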